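\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title{The Boyle--Handelman theorem with sharp bounds, and the generalized spectral conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every nonzero spectrum permitted by the Boyle--Handelman theorem is realized constructively, with a polynomial bound on the order of the matrix. Under Laffey's hypotheses the order is $O(n^2/(MG))$, where $G$ is the spectral gap and $M$ is a lower bound for the power sums, and this is best possible. The construction also yields a proof of the generalized spectral conjecture of Boyle and Handelman for every unital subring of $\R$, including $\Z$.
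\end{abstract}

\section{Introduction}

Consider a list $\sigma=(\lambda_1,\dots,\lambda_n)$ of complex numbers, and put
\[
s_k=\lambda_1^k+\dots+\lambda_n^k,\qquad f(t)=\prod_{i=1}^n(1-\lambda_it).
\]
The list is \emph{realizable} if some entrywise nonnegative matrix has it as its spectrum. We write $N(\sigma)$ for the least $N\ge n$ such that $\sigma$ with $N-n$ zeros added is realizable. By the inequalities of Johnson \cite{J} and Loewy and London \cite{LL}, such an $N$ satisfies
\[
\textbf{(JLL)}\qquad N^{k-1}s_{km}\ge s_m^k\qquad(k,m\ge1).
\]

Let $R$ be a subring of $\R$ containing $1$. If $\sigma$ with some zeros added is the spectrum of a primitive matrix over $R$, then, after reordering:
\begin{enumerate}
\item[(i)] $\lambda_1>0$, and $\lambda_1>|\lambda_j|$ for all $j>1$;
\item[(ii)] $f\in R[t]$;
\item[(iii)] if $R\ne\Z$, all $s_k\ge0$, and $s_m>0$ implies $s_{km}>0$ for all $k$;\\
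if $R=\Z$, the net traces $\sum_{e\mid k}\mu(k/e)s_e$ are all nonnegative.
\end{enumerate}
The \emph{spectral conjecture} of Boyle and Handelman \cite{BH91} says that these conditions are sufficient. They proved it for $R=\R$, and for general $R$ when $s_1>0$ or when $\lambda_1$ is in $R$ or is a quadratic integer over $R$. Kim, Ormes and Roush \cite{KOR} proved it for $\Z$ and $\mathbb Q$.

The proof in \cite{BH91} does not give a usable bound for $N(\sigma)$. Laffey \cite{L} found a construction over $\R$ under the extra hypothesis that $s_k>0$ for all $k\ge2$. His bound involves the \emph{gap} and the \emph{floor}
\[
G=1-\max_{j>1}|\lambda_j|/\lambda_1,\qquad M=\min\Big\{1,\ \inf_{k\ge2}s_k/\lambda_1^k\Big\}
\]
(we put $G=1$ if $n=1$). For $\lambda_1=1$ the bound exceeds $(n/(MG))^n$. It is the only general bound known to us, and it is discussed in \cite[Section 4]{BSs}. Sharper results are available for special lists \cite{LS06,LS08}, and McNew and Ormes \cite{MO} treat a special case using polynomial matrices.

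There is also a finer question. Square matrices over $R$ are \emph{strong shift equivalent over $R$} if they are joined by a chain of moves $UV\to VU$, with $U,V$ rectangular matrices over $R$. Over $\R$ this means that their Jordan forms agree away from $0$. The \emph{generalized spectral conjecture} \cite{BH91,BH93,B} says that each matrix over $R$ whose spectrum satisfies (i)--(iii) is strong shift equivalent over $R$ to a primitive matrix. Special cases are proved in \cite{BH93}. Boyle and Schmieding \cite{BSg} show that the conjecture is equivalent to its weaker form for shift equivalence, and record it as open both for $\R$ and for $\Z$.

In this paper the extra hypothesis in Laffey's theorem is removed, and his bound is replaced by one of optimal order. The resulting matrices are then used to prove the generalized spectral conjecture.

We take from \cite{KOR} the plan of dividing $f$ by polynomials that account for the short cycles, and then truncating the quotient. Block companion matrices like those of Section 2 occur in work of Laffey and \v Smigoc; see \cite{LS08} and \cite[Section 2]{LLS}. Lemma \ref{smith} uses a rounding device of the kind found in Harbater's work \cite{H} on convergent integer power series.

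\section{A matrix related to the division of power series}

Write $[t^k]F$ for the coefficient of $t^k$ in $F$. Given polynomials
\[
b_i(t)=1-w_{i1}t-\dots-w_{im_i}t^{m_i}\qquad(0\le i\le q,\ m_i\ge1),
\]
let $p=m_0+\dots+m_q$ and $F_i=f/(b_0b_1\cdots b_i)$. For $N>p$ with $N\ge n$, define an $N\times N$ matrix $X$ as follows.

All superdiagonal entries are $1$. The indices $1,\dots,p$ are cut into consecutive segments of lengths $m_0,\dots,m_q$, and the diagonal block belonging to segment $i$ is
\[
\begin{pmatrix}
w_{i1}&1&&\\
w_{i2}&0&\ddots&\\
\vdots&&\ddots&1\\
w_{im_i}&0&\cdots&0
\end{pmatrix}.
\]
The last row is
\[
X_{Nj}=\begin{cases}-[t^{N+1-j}]F_i&\text{if $j$ lies in segment $i$},\\
-[t^{N+1-j}]F_q&\text{if }j>p.\end{cases}
\]
All other entries are $0$.

\begin{proposition}\label{matrix}
We have $\det(I-tX)=f(t)$. Thus the spectrum of $X$ is $\sigma$ with $N-n$ zeros added.
\end{proposition}

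If $f$ and the $b_i$ lie in $R[t]$, then $X$ has entries in $R$. It is nonnegative provided that all $w_{ik}\ge0$, that $1-F_q$ has nonnegative coefficients, and that $[t^k]F_i<0$ for all $i$ and all $k>N-p$. Our task is to achieve this with $p$ and $N-p$ small.

\section{Main theorems}

Let $J$ be the least integer $N\ge n$ for which (JLL) holds, so that $J\le N(\sigma)$. It exists under (i)--(iii). Indeed, when $\lambda_1=1$ the nonzero $s_k$ have a positive lower bound $M'\le 1$, and any $N\ge n^2/M'$ will do. Put
\[
\Lambda=G^{-1}\log(2n).
\]

\begin{theorem}\label{upper}
There is an absolute constant $C$ with the following property. Let $R\ne\Z$, and let $\sigma$ satisfy (i)--(iii). Suppose that either
\begin{enumerate}
\item[(a)] $N\ge C\Lambda(J+\Lambda)$, or
\item[(b)] $M>0$ and $N\ge Cn^2/(MG)$.
\end{enumerate}
Then $\sigma$ with $N-n$ zeros added is the spectrum of a primitive matrix over $R$ of the form $X$.
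\end{theorem}

Part (b) has Laffey's hypotheses. Part (a) covers the whole Boyle--Handelman theorem, and it is a converse to (JLL): if the gap is bounded away from $0$, then $N(\sigma)$ lies between $J$ and $O(J\log 2n)$. Both bounds are attained, up to constant factors.

\begin{theorem}\label{lower}
Let $0<G\le1/4$.
\begin{enumerate}
\item[(a)] There are absolute constants $n_0$ and $c_0>0$ with the following property. For all integers $J\ge n\ge\max(n_0,G^{-4})$, some list of length $n$ satisfies (i)--(iii) over $\R$, has gap at least $G$ and the given value of $J$, and has $N(\sigma)\ge c_0JG^{-1}\log(2n)$.
\item[(b)] For $0<\varepsilon\le1$ there is $c_\varepsilon>0$, depending only on $\varepsilon$, with the following property. For all $0<M\le1$ and $n\ge3000M^{-\varepsilon}$, some list of length $n$ satisfies (i)--(iii) over $\R$, has gap at least $G$ and floor at least $M$, and has $N(\sigma)\ge c_\varepsilon n^2/(MG)$.
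\end{enumerate}
\end{theorem}

In the range of Theorem \ref{lower}(a) we have $\Lambda=O(J)$, so the upper bound there is $O(J\Lambda)$.

\begin{theorem}\label{gsc}
Let $R$ be any subring of $\R$ containing $1$, and let $A$ be a square matrix over $R$ whose spectrum satisfies (i)--(iii). Then $A$ is strong shift equivalent over $R$ to a primitive matrix.
\end{theorem}

In particular, (i)--(iii) are the only restrictions on the nonsingular part of the Jordan form of a primitive real matrix, and on the shift equivalence class over $\Z$ of a primitive integer matrix.

\section{Proofs of the results}

\subsection{Proof of Proposition \ref{matrix}}

Let $\Delta_j$ be the leading principal minor of order $j$ of $I-tX$, with $\Delta_0=1$. Expansion along the last row gives
\[
\det(I-tX)=\Delta_{N-1}-\sum_{j=1}^NX_{Nj}t^{N+1-j}\Delta_{j-1}.
\]
Write $[F]_k$ for the truncation of $F$ at degree $k$. If $j$ is the $a$th index of segment $i$, then $\Delta_{j-1}=b_0\cdots b_{i-1}[b_i]_{a-1}$. If $j>p$, then $\Delta_{j-1}=b_0\cdots b_q$.

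Put $N_i=N-m_0-\dots-m_{i-1}$ and $F_{-1}=f$. Since $F_{i-1}=b_iF_i$,
\[
[F_{i-1}]_{N_i}=b_i[F_i]_{N_{i+1}}+\sum_{a=1}^{m_i}\big([t^{N_i+1-a}]F_i\big)\,t^{N_i+1-a}[b_i]_{a-1}.
\]
Multiply by $b_0\cdots b_{i-1}$ and sum over $i$. This gives
\[
f=b_0\cdots b_q[F_q]_{N-p}-\sum_{j\le p}X_{Nj}t^{N+1-j}\Delta_{j-1},
\]
which is the expansion above. \qed

\subsection{Proof of Theorem \ref{upper}}

The letter $C$ denotes absolute constants, which may change from line to line. We rescale $t$ so that $\lambda_1=1$; this changes no signs. A series is then called \emph{admissible} if its coefficient of $t^k$ lies in $R_k=\lambda^{-k}R$, where $\lambda$ is the original value of $\lambda_1$. A subring $R\neq\Z$ contains an element of $(0,1)$, so in that case each $R_k$ is dense in $\R$.

For a series $g$ with $g(0)=1$, define $s_k(g)$ by $g=\exp(-\sum_{k\ge1}s_k(g)t^k/k)$. Then $s_k(f)=s_k$ and $s_k(gh)=s_k(g)+s_k(h)$.

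Fix an integer $L\ge20\Lambda$. Since $|s_k-1|\le ne^{-Gk}$,
\begin{equation}\label{sk}
|s_k-1|\le ne^{-7k/L}\quad(k\ge1),\qquad |s_k-1|\le\tfrac14e^{-7k/L}\quad(k\ge L).
\end{equation}

The polynomial $b_0$ will be an admissible $d(t)=1-\varphi(rt)$, where
\begin{equation}\label{d}
\varphi(z)=\sum_{k=L+1}^{2L}c_kz^k,\quad\varphi(1)=1,\quad\Big|c_k-\frac1L\Big|\le\frac1{L^2},\quad e^{-4}\le r^L\le e^{-3}.
\end{equation}
To obtain it, choose $d_k\in R_k$, for $L<k\le2L$, equal to $e^{-7k/(2L)}/L$ up to a relative error of at most $\epsilon=1/(10L)$. Define $r>0$ by $\sum d_kr^{-k}=1$, and put $c_k=d_kr^{-k}$. Then $e^{7/2}r^L\in[1-\epsilon,1+\epsilon]$, and (\ref{d}) follows.

\begin{lemma}\label{dom}
There is an absolute $c\in(0,1]$ such that the only zero of $1-\varphi$ in $|z|\le e^{c/L}$ is a simple zero at $1$. On the circle $\Gamma:|z|=e^{c/L}$, with $x=2+L|1-z|$, we have $|1-\varphi|\ge1/C$ and $|\varphi|\le C/x$. The numbers $\tau_k=r^{-k}s_k(d)$ vanish for $k\le L$, and for all $k$ they satisfy
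\[
0\le\tau_k\le3,\qquad|\tau_k-1|\le Ce^{-ck/L}.
\]
\end{lemma}

\begin{proof}
On $|z|\le e^{1/L}$ we have $|\varphi|\le C$, $|\varphi'|\le CL$ and $|\varphi''|\le CL^2$. Comparison with a geometric sum gives $|\varphi|\le C/(L|1-z|)+C/L$, and hence $|\varphi|\le C/x$.

As $L<\varphi'(1)\le2L$, there is an absolute $a\in(0,1)$ such that $|1-\varphi|\ge L|1-z|/2$ for $|1-z|\le a/L$. For $z=e^{i\theta}$ with $|1-z|\ge a/(2L)$,
\[
\operatorname{Re}(1-\varphi)=\sum c_k(1-\cos k\theta)\ge\frac12\left(1-\left|\frac{\sin(L\theta/2)}{L\sin(\theta/2)}\right|\right)\ge a',
\]
with $a'>0$ absolute. If $c$ is small, the bound on $\varphi'$ therefore gives $|1-\varphi|\ge a'/2$ whenever $1\le|z|\le e^{c/L}$ and $|1-z|\ge a/L$. Also $|\varphi|<1$ for $|z|<1$. This proves the assertions about $\varphi$.

Consequently, for $\Psi$ analytic on $|z|\le e^{c/L}$, the residue theorem gives
\begin{equation}\label{res}
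\left|[z^k]\frac{\Psi}{1-\varphi}-\frac{\Psi(1)}{\varphi'(1)}\right|\le\frac CL\,e^{-ck/L}\max_\Gamma x^2|\Psi|,
\end{equation}
because the mean of $x^{-2}$ over $\Gamma$ is at most $C/L$.

Now $\sum\tau_kz^k=z\varphi'/(1-\varphi)$. So $\tau_k=0$ for $k\le L$, and $\tau_k=kc_k\le3$ for $L<k\le2L$. For $k>2L$, $\tau_k$ is a weighted average of earlier terms. For $k>4L$ we have $\tau_k=[z^k]\,z\varphi'\varphi^2/(1-\varphi)$, and we apply (\ref{res}) with $\Psi=z\varphi'\varphi^2$. For $k\le4L$ the last estimate is trivial.
\end{proof}

By (\ref{sk}), (\ref{d}) and the lemma, $0\le s_k(d)\le s_k/2$ for every $k$. The next lemma deals with the last quotient $F_q$.

\begin{lemma}\label{last}
There is an absolute integer $\kappa\ge2$ such that, with $K=\kappa L$, the following holds. Suppose that $b$ is a real polynomial with $b(0)=1$, and that
\begin{equation}\label{hyp}
s_k\big(f/(db)\big)=0\quad(k\le K),\qquad|s_k(b)|\le2e^{-7k/L}\quad(k>K).
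\end{equation}
Then $f/(db)=1-\sum_{k>K}a_kt^k$ with every $a_k>0$.
\end{lemma}

\begin{proof}
Let $g=f/(db)=1-\sum_{k\ge1} a_kt^k$, so that $a_k=0$ for $k\le K$. Put $v_k=1-s_k(g)$. Then $v_k=1$ for $k\le K$. For $k>K$ write $v_k=r^k(1+\epsilon_k)$. By (\ref{sk}), (\ref{hyp}) and Lemma \ref{dom}, $|\epsilon_k|\le Ce^{-ck/L}$, with $C$ independent of $\kappa$. Choose $\kappa$ so that $|\epsilon_k|\le1$ for $k>K$ and $\sum_{k>K}|\epsilon_k|/k\le1/4$.

Let $h=g/(1-t)=\sum h_kt^k$. Then
\[
h(z/r)=\exp\Big(\sum_{k\le K}\frac{r^{-k}-1}kz^k\Big)\cdot\frac1{1-z}\exp\Big(\sum_{k>K}\frac{\epsilon_k}kz^k\Big).
\]
The first factor has nonnegative coefficients, and those of $z,\dots,z^K$ are at least $\log(1/r)\ge3/L$. All coefficients of the second factor are at least $2-e^{1/4}>1/2$. Hence $h_k\ge3r^k$ for $k\ge K$, and so $h_{k-1}>v_k\ge0$ for $k>K$.

Since $h_{k-1}=1-\sum_{j<k}a_j$, Newton's identities read
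\[
ka_k=s_k(g)-\sum_{j<k}a_js_{k-j}(g)=h_{k-1}-v_k+\sum_{j<k}a_jv_{k-j}.
\]
The result follows by induction on $k$.
\end{proof}

From now on $\kappa$ is fixed, and $C$ may depend on it.

\begin{lemma}\label{short}
Let $R\ne\Z$ and $L=\lceil20\Lambda\rceil$. There are admissible polynomials $b_1,\dots,b_q$, each of the form $1-w$ with $w(0)=0$ and with nonnegative coefficients in $w$, such that:
\begin{enumerate}
\item[(1)] the product $b=b_1\cdots b_q$ satisfies (\ref{hyp});
\item[(2)] for each $i$ with $0\le i\le q$ there is an integer $\ell\in[1,L]$ such that the numbers $\beta_k=s_k(b_1\cdots b_i)$ satisfy $\beta_k=s_k$ for $k<\ell$, and $0\le\beta_k\le Cne^{-7k/\ell}$ for all $k$;
\item[(3)] $\deg b\le C\Lambda(J+\Lambda)$ in case (a), and $\deg b\le Cn^2/(MG)$ in case (b).
\end{enumerate}
\end{lemma}

\begin{proof}
We partition $\{1,\dots,K\}$ into intervals $I$, with $\ell_I=\min I$ and $\max I<2\ell_I$, and attach a number $J_I$ to each.
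\begin{itemize}
\item In case (a) the intervals are single points, and $J_I=J$.
\item In case (b) they are the sets $[2^i,2^{i+1})\cap\{1,\dots,K\}$, and $J_I=(1+ne^{-G\ell_I})^2/M$.
\end{itemize}
Put $S_I=\max_{k\in I}s_k$. In both cases
\begin{equation}\label{key}
S_I^{\,j}/J_I^{\,j-1}\le s_k\qquad\text{whenever } j\ge2\text{ and }\ell_I\le k/j\le\max I.
\end{equation}
In case (a) this is (JLL). In case (b) the left side is at most $M$.

Let $B=128e^{14\kappa}$, and treat the intervals in increasing order. On reaching $I$, let $g$ be the quotient of $f/d$ by the polynomials already chosen. Assume inductively that $s_k(g)=0$ for $k<\ell_I$, and that $0\le s_k(g)\le s_k$ for $k\in I$. This holds for the first interval.

For $k\in I$, the number $a_k=s_k(g)/k$ equals $-[t^k]g$, because $k<2\ell_I$. So it lies in $R_k$. Put $P=\lceil BJ_I|I|/\ell_I\rceil$. By density, $a_k$ is a sum of $P$ elements of $R_k\cap[0,2a_k/P]$. In this way we write $\sum_{k\in I}a_kt^k$ as a sum of $P$ admissible polynomials $w$. The new $b_i$ are the corresponding polynomials $1-w$, omitting any that equal $1$.

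The coefficients of each $w$ are at most $2S_I/(\ell_IP)$, and $w(1)\le2S_I/(BJ_I)$. We have
\[
s_k(1-w)=\sum_{j\ge1}\frac kj\,[t^k]w^j .
\]
Sum this over the $P$ polynomials. The terms with $j=1$ give $s_k(g)$ for $k\in I$, and $0$ otherwise. So the new quotient has zero power sums for $k\le\max I$. For $j\ge2$, the $j$th terms vanish unless $\ell_I\le k/j\le\max I$. In that case, by (\ref{key}), their sum is at most
\begin{equation}\label{jterm}
P\cdot2\ell_I\cdot\frac{2S_I}{\ell_IP}\Big(\frac{2S_I}{BJ_I}\Big)^{j-1}\le4(2/B)^{j-1}s_k.
\end{equation}
For given $j$ and $k$, at most one interval is involved. Hence the terms with $j\ge2$, from all the polynomials chosen so far, total at most $s_k/2$. As $0\le s_k(d)\le s_k/2$, the inductive assumption holds for the next interval.

Suppose that $b_1,\dots,b_i$ all have degree at most $\kappa\ell$. For $k>\kappa\ell$, only terms with $j\ge k/(\kappa\ell)>1$ contribute to $\beta_k$, and for them $j-1\ge k/(2\kappa\ell)$. So (\ref{jterm}) gives
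\[
\beta_k\le8(2/B)^{k/(2\kappa\ell)}s_k\le e^{-7k/\ell}s_k\qquad(k>\kappa\ell).
\]
Also $0\le\beta_k\le2n$ for every $k$. Taking $i=q$ and $\ell=L$ proves (1). For (2), take $\ell=\min(\ell_I,L)$, where $I$ is the interval that produced $b_i$, and recall that $s_k(d)=0$ for $k\le L$. If $i=0$, take $\ell=1$.

Finally, $\deg b\le\sum_I(2BJ_I|I|+2\ell_I)$. In case (a) this is at most $CK(J+K)$. In case (b) it is at most
\[
\frac CM\sum_{2^i\le K}2^i\big(1+n^2e^{-G2^i}\big)\le\frac CM\Big(K+\frac{n^2}G\Big)\le\frac{Cn^2}{MG}.\qedhere
\]
\end{proof}

It remains to find the point beyond which the intermediate quotients have negative coefficients.

\begin{lemma}\label{tail}
Let $F=f/(b_1\cdots b_i)$, where $0\le i\le q$. Then $[t^k](F/d)<0$ for all $k\ge C_1nL$, where $C_1$ is absolute.
\end{lemma}

\begin{proof}
Take $\ell$ and $\beta_k$ from Lemma \ref{short}(2), and put $\Psi(z)=F(z/r)=\sum\Psi_kz^k$. We must show that $[z^k]\,\Psi/(1-\varphi)<0$. We first make three estimates.

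\emph{The coefficients of $\Psi$.} Put $\omega=e^{6/\ell}$ and
\[
\Big\|\sum u_kt^k\Big\|=\sum_k|u_k|\omega^k+\sup_kk|u_k|\omega^k.
\]
This norm is submultiplicative, by the product rule. Let $Q=\exp(\sum_{k<\ell}t^k/k)=\sum Q_jt^j$, and let $E=(1-t)Q$ be the Weierstrass factor. Then
\[
F(t)=\prod_{j=1}^nE(\lambda_jt)\cdot\exp\Big(\sum_{k\ge\ell}\beta_kt^k/k\Big).
\]
The series in the exponent has norm at most $Cn$.

Since $E'=-t^{\ell-1}Q$, we have $E=1-\sum_{j\ge0}Q_jt^{j+\ell}/(j+\ell)$. Here $Q_j\ge0$ and $Q(\omega)\le C\ell$. For $j<\ell$ we have $Q_j=1$. For $j\ge\ell$, the identity $jQ_j=\sum_{0<a<\ell}Q_{j-a}$ gives $Q_j\omega^j\le\omega^\ell Q(\omega)/\ell\le C$. Hence $\|E(\lambda_jt)\|\le\|E\|\le C$, and $\|F\|\le e^{Cn}$. As $1/r\le e^{4/\ell}$,
\begin{equation}\label{e1}
|\Psi_k|\le k^{-1}e^{Cn-2k/\ell}\qquad(k\ge1).
\end{equation}

\emph{The value at $1$.} With $v_k=1-s_k+\beta_k$,
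\[
\Psi(z)=(1-z/r)\exp\Big(\sum_{k\ge1}v_kr^{-k}z^k/k\Big).
\]
Here $v_k=1$ for $k<\ell$, and $|v_k|r^{-k}\le Cne^{-3k/L}$ for all $k$. Therefore
\begin{equation}\label{e2}
-\Psi(1)\ge\frac3L\cdot\ell\cdot\exp\Big(-Cn\sum_{k\ge\ell}\frac{e^{-3k/L}}k\Big)\ge e^{-CnL/\ell}.
\end{equation}

\emph{The size on $\Gamma$.} On $\Gamma$ we have $|z^k-1|\le e^{k/L}\min(kx/L,2)$, and $|r-z|/(1-r)\le x$. Splitting the sum below at $k=L/x$ gives
\begin{equation}\label{e3}
\Big|\frac{\Psi(z)}{\Psi(1)}\Big|\le x\exp\Big(Cn\sum_{k\ge1}e^{-2k/L}\min\Big(\frac xL,\frac2k\Big)\Big)\le x^{Cn}.
\end{equation}

By (\ref{e3}) and Lemma \ref{dom}, there is a positive integer $m\le Cn$ such that $x^2|\Psi\varphi^m|\le e^{Cn}|\Psi(1)|$ on $\Gamma$. Write
\[
\frac\Psi{1-\varphi}=\frac{\Psi\varphi^m}{1-\varphi}+\Psi\,(1+\varphi+\dots+\varphi^{m-1}).
\]
By (\ref{res}), the coefficient of $z^k$ in the first term differs from $\Psi(1)/\varphi'(1)$ by at most $e^{Cn-ck/L}|\Psi(1)|/L$.

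The polynomial $\varphi^j$ has degree $2jL$ and nonnegative coefficients with sum $1$. So for $k\ge4mL$, the coefficient of $z^k$ in the second term has modulus at most $m\max_{j\ge k/2}|\Psi_j|$. By (\ref{e1}) and (\ref{e2}), this is at most $e^{(CnL-k)/\ell}|\Psi(1)|/L$.

For $k\ge C_1nL$ with $C_1$ large, each error is less than $|\Psi(1)|/(4L)$. Since $\Psi(1)<0$ and $0<\varphi'(1)\le2L$, the coefficient is negative.
\end{proof}

Now form $X$ from $b_0=d,b_1,\dots,b_q$, in the original variable, with any $N\ge p+C_1nL$ (we may assume $C_1\geq1$). By Lemmas \ref{last}--\ref{tail}, $X$ is a nonnegative matrix over $R$, and $X_{Nj}>0$ for $j\le p$. The entry $X_{N1}$ closes a cycle through all the indices, and the block of $d$ has cycles of lengths $L+1$ and $L+2$. So $X$ is primitive, and Proposition \ref{matrix} gives its spectrum. Since $p=2L+\deg b$, and $nL$ is at most both $CJ\Lambda$ and $Cn^2/G$, the bounds follow from Lemma \ref{short}(3). \qed

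\subsection{Proof of Theorem \ref{lower}}

\emph{Part (a).} Let $a=\lfloor(\log n)/(72G)\rfloor$, which is positive for large $n$, and let $\psi(x)=4^{x^2-9a^2}$. For $1\le k<6a$ define $y_k\in[0,1]$ by
\[
y_k=\psi(k)\quad(2a\le k<3a),\qquad y_k=\psi(k/2)^2/J\quad(4a\le k<6a),
\]
and $y_k=0$ otherwise. Let $g$ be the truncation at degree $n-1$ of
\[
h(t)=\exp\Big(\sum_{k<6a}(1-y_k)t^k/k\Big).
\]
Let $\sigma$ be the list of length $n$ with $f=(1-t)g$.

On $|t|\le(1-G)^{-2}\le e^{3G}$, the exponent has modulus at most $6ae^{18aG}\le n^{1/2}\log n$. Since $Gn\ge n^{3/4}$, Cauchy's estimate gives, for $n\ge n_0$,
\[
|g/h-1|\le G^{-1}\exp(2n^{1/2}\log n-Gn)\le G/4\qquad\text{on }|t|\le(1-G)^{-1}.
\]
So $g$ has no zero in this disc, and $\sigma$ has gap at least $G$. We have $s_k=y_k$ for $k<6a$. For $k\ge6a$, Cauchy's estimate for $\log(g/h)$ gives $|s_k-1|\le k(1-G)^kG/2\le1/2$.

We check (JLL) with $N=J$. If $km\ge6a$, it follows from $s_{km}\ge1/2$, $s_m\le3/2$ and $J\ge5$. If $km<6a$, $k\ge2$ and $s_m>0$, then $k=2$ and $2a\le m<3a$, and equality holds. Thus (iii) holds, and $\sigma$ has the prescribed value of $J$.

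Suppose that a nonnegative $N\times N$ matrix $A$ has these power sums. Put $z_v=\sum_m(A^m)_{vv}/s_m$, where $m$ runs over $[2a,3a)$. Then $\sum_vz_v=a$. As $(A^m)_{vv}(A^{m'})_{vv}\le(A^{m+m'})_{vv}$,
\[
\frac{a^2}N\le\sum_vz_v^2\le\sum_{m,m'}\frac{s_{m+m'}}{s_ms_{m'}}=\frac1J\sum_{m,m'}2^{-(m-m')^2}\le\frac{3a}J.
\]
Hence $N\ge aJ/3$, which proves (a).

\medskip
For part (b) we need an extension of the inequality $Ns_{2a}\ge s_a^2$. Its proof uses the first-entrance decomposition familiar from Markov chains.

\begin{lemma}\label{newjll}
If $A$ is a nonnegative $N\times N$ matrix and $s_k=\operatorname{tr}A^k$, then for all positive integers $a,e,q$,
\[
\Big(\sum_{i=0}^{q-1}s_{a+ie}\Big)^2\le\Big(N+\sum_{i=1}^{q-1}s_{ie}\Big)\Big(\sum_{i=0}^{2q-2}s_{2a+ie}\Big).
\]
\end{lemma}

\begin{proof}
Fix an index $v$, and put $u_k=(A^k)_{vv}$ for $k\ge0$. For $0\le j<q$, let $\pi_j$ be the total weight of the walks from $v$ to $v$ of length $a+je$ that are not at $v$ at any time $a+ie$ with $0\le i<j$. Then $u_{a+ie}=\sum_{j\le i}\pi_ju_{(i-j)e}$ for $i<q$. For all $i$, we have $u_{2a+ie}\ge\sum_{j\le\min(i,q-1)}\pi_ju_{a+(i-j)e}$.

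With $\pi=\sum\pi_j$ and $\alpha=\sum_{i<q}u_{a+ie}$, it follows that
\[
\alpha\le\pi\sum_{i=0}^{q-1}u_{ie},\qquad\pi\alpha\le\sum_{i=0}^{2q-2}u_{2a+ie}.
\]
So $\alpha^2$ is at most the product of these two sums. Take square roots, sum over $v$, and apply the Cauchy--Schwarz inequality.
\end{proof}

\emph{Part (b).} Let $a$ be the largest odd integer not exceeding $1/(4G)$, and put $\rho=2^{-1/(2a)}$. Then $a\ge1/(12G)$ and $\rho\le1-G$. Let $m\ge0$ be the largest integer with $4^m\le1/M$ and $9^m\le n/12$, and let $\delta=3^{-1/\varepsilon}$. By maximality, either $4^{-m}<4M$ or $9^m\ge M^{-\varepsilon}$. In both cases $\delta^{2m}\le4M$. Put
\[
\Theta(y)=(1-2y)^{2m}+6(y-y^{1+M})\qquad(0<y<1).
\]
If $|1-2y|\ge1/2$, the first term is at least $M$. Otherwise the second is at least $6My(1-y)\ge M$. So $\Theta\ge M$. If $|1-2y|\le\delta$, then $\Theta(y)\le4M+6My\log(1/y)\le7M$.

Write $\Theta-1$ as a sum of $9^m+11$ terms $\pm y^\alpha$ with $\alpha\ge1$. Let $\sigma$ consist of:
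\begin{itemize}
\item the entry $1$;
\item an entry $\rho^\alpha$ for each term $+y^\alpha$;
\item three entries $\rho^\alpha,i\rho^\alpha,-i\rho^\alpha$ for each term $-y^\alpha$;
\item $\lfloor n/8\rfloor$ copies of $(\rho,\rho,i\rho,-i\rho)$.
\end{itemize}
These are at most $n$ entries, and we fill the list with zeros. Then $s_k=\Theta(\rho^k)$ for $k\equiv2\pmod4$, and $s_k\ge1+2\lfloor n/8\rfloor\rho^k$ for all other $k$. So (i)--(iii) hold, the gap is at least $G$, and the floor is at least $M$.

Apply Lemma \ref{newjll} with $e=4$ and $q=\lceil\delta a/8\rceil$. The indices on the left are odd and at most $2a$, so each term there is at least $n/9$. The indices $k$ in the last sum satisfy $k\equiv2\pmod4$ and $2a\le k\le2a+\delta a$. So $|1-2\rho^k|\le\delta$ and $s_k\le7M$. Thus $(qn/9)^2\le14qM(N+qn)$, and
\[
N\ge q\Big(\frac{n^2}{1134M}-n\Big)\ge\frac\delta{96G}\cdot\frac{n^2}{2268M}.
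\]
This proves (b). \qed

\subsection{Proof of Theorem \ref{gsc}}

An \emph{elementary} matrix is one that differs from $I$ in at most one off-diagonal entry. For square matrices over $R[t]$, write $\Phi\sim\Phi'$ if $U(\Phi\oplus I)V=\Phi'\oplus I$, for some identity blocks and some products $U,V$ of elementary matrices over $R[t]$. If $\Phi$ has a unitriangular principal block, then $\Phi$ is equivalent in this sense to the Schur complement of that block. We use the following result of Boyle and Schmieding \cite{BSk}.
\begin{quote}
Square matrices $A,A'$ over a ring $R$ are strong shift equivalent over $R$ if and only if $I-tA\sim I-tA'$.
\end{quote}

Let $A$ be $n\times n$ with spectrum $\sigma$, and put $\lambda=\lambda_1$. We shall bring $I-tA$ very close to $I-tX$ by elementary operations, and then absorb the error.

First suppose that $R=\Z$ and $\lambda\le1$. The product of the nonzero eigenvalues is a nonzero integer, so $f=1-t$. A singular integer matrix is similar over $\Z$ to one with a zero column, and so is strong shift equivalent to a smaller matrix. Repeating this reduces $A$ to the matrix $(1)$. From now on we assume that $\lambda>1$ if $R=\Z$.

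\medskip\noindent\emph{Step 1. The matrix $X$ over $\Z$.} This step gives another proof of the theorem of \cite{KOR}. Let $R=\Z$, and rescale as in Section 4.2. Take $L$ large. The spacing $\lambda^{-k}$ of $R_k$ is then small enough for an admissible $d$ satisfying (\ref{d}) to exist, and also $\lambda r>e^{1/L}$. Lemmas \ref{dom} and \ref{last} make no use of density.

There are unique integers $o_m$ such that
\[
f/d\equiv b:=\prod_{m\le K}\big(1-(t/\lambda)^m\big)^{o_m}\pmod{t^{K+1}}.
\]
They are given by $mo_m=\sum_{e\mid m}\mu(m/e)\lambda^e(s_e-s_e(d))$. For $m\le L$ this is a net trace of the original list. For $m>L$ it is at least $\lambda^m/2-nm\lambda^{m/2}>0$. So all $o_m\ge0$, and consequently $mo_m\le\lambda^ms_m\le n\lambda^m$. For $k>K$, and $L$ large,
\[
0\le s_k(b)=\lambda^{-k}\sum_{m\mid k,\ m\le K}mo_m\le nk\lambda^{-k/2}\le e^{-7k/L}.
\]
So Lemma \ref{last} applies.

Let $b_1,\dots,b_q$ be the factors $1-(t/\lambda)^m$ of $b$, with repetitions. Each $\Psi(z)=(f/(b_1\cdots b_i))(z/r)$ is analytic for $|z|<\lambda r$. Moreover $\Psi(1)<0$, because $f$ has exactly one zero, a simple one, in $[0,1/r]$. By (\ref{res}), $[z^k]\,\Psi/(1-\varphi)$ tends to a negative limit. In the original variable this coefficient is multiplied by $(\lambda r)^k$. Hence, for large $N$, the matrix $X$ is a primitive integer matrix whose entries $X_{Nj}$, $j\le p$, are at least $2$.

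\medskip
We now return to the original variable and to an arbitrary $R$. Take $X$ from Step 1 or from Section 4.2, with $N$ so large that $N'=N-K\ge\max(n,p)$. By Lemma \ref{last}, the last row of $X$ is positive in its first $N'$ places and zero in the others. Choose $\eta\in R$ with $0<\eta<X_{N1}$.

Write $X=X_0+X_1$, where $X_0$ is $X$ with its last row replaced by $(\eta,0,\dots,0)$. Then $X_0$ is primitive. It contains the block of $d$, so its spectral radius $\rho_0$ is at least $\lambda r$. The matrix $X_1$ is nonnegative, and its nonzero columns are exactly the first $N'$. Since $r>1-G$, we can choose $\varrho>0$ with
\[
(1-G)\lambda<1/\varrho<\lambda r,\qquad\text{and }\varrho<1\text{ if }R=\Z.
\]
Then $\varrho\rho_0>1$, and $f$ has exactly one zero, a simple one, in the disc $D=\{|t|\le\varrho\}$.

\medskip\noindent\emph{Step 2. Equivalence over convergent series.} Let $\mathcal A$ be the ring of power series over $R$ that have integer constant term and radius of convergence greater than $\varrho$.

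\begin{lemma}\label{smith}
Let $\Phi$ be a square matrix over $\mathcal A$ with $\Phi(0)=I$ and $\det\Phi=f$. Then elementary row and column operations over $\mathcal A$ reduce $\Phi$ to $\operatorname{diag}(f,1,\dots,1)$.
\end{lemma}

\begin{proof}
Zeros are counted, and interpolation is understood, with multiplicity. Call $a\in\mathcal A$ \emph{normal} if $a(0)=\pm1$, and let $\nu(a)$ be its number of zeros in $D$. A normal $a$ divides every $b\in\mathcal A$ that vanishes at these zeros. In particular, $a$ is a unit if $\nu(a)=0$.

We claim that if $a$ is normal and does not divide $b$, then there is a normal $b'$ with $b'\equiv b\pmod a$ and $\nu(b')<\nu(a)$.

Let $P\ne0$ be the real polynomial of degree less than $\nu(a)$ that interpolates $b$ at the zeros of $a$ in $D$. Write $P=t^jP_1$ with $P_1(0)\ne0$. Take $\epsilon>0$ smaller than the moduli of these zeros, and let $w$ be a real polynomial interpolating $-\log(1-\epsilon/t)$ at them. The entire function $y=(t-\epsilon)^jP_1e^{jw}$ also interpolates $b$ there. It has fewer than $\nu(a)$ zeros, and $y(0)\ne0$.

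Put $b'=ye^{a\zeta}$, where the real series $\zeta=\sum\zeta_kt^k$ is chosen recursively. Choose $\zeta_0$ so that $b'(0)=\pm1$. For $k\ge1$, the coefficient $[t^k]b'$ is $\pm\zeta_k$ plus a function of $\zeta_0,\dots,\zeta_{k-1}$. We can make it lie in $R$, with $|\zeta_k|\le1$ if $R=\Z$, and with $|\zeta_k|\le(2\varrho)^{-k}$ otherwise. Then $\zeta$ has radius of convergence greater than $\varrho$, so $b'\in\mathcal A$. It has the same zeros in $D$ as $y$, and $b'-b$ vanishes at the zeros of $a$ in $D$. This proves the claim.

By the claim, Euclid's algorithm reduces any column with a normal entry to the form $(a,0,\dots,0)^T$ with $a$ normal. The constant term of the remaining block is an invertible integer matrix, so integer row operations produce a normal entry in its first column. Continuing, we make $\Phi$ triangular, with normal diagonal entries whose product is $f$.

All but one of these entries are units. Clearing their rows and columns leaves a diagonal matrix. Since signed transpositions and the matrices $\operatorname{diag}(u,u^{-1})$ are products of elementary matrices, the lemma follows.
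\end{proof}

The trailing $K\times K$ block of $I-tX$ is unitriangular. Let $\Phi_0$ be its Schur complement, which has order $N'$. Both $\Phi_0$ and $(I-tA)\oplus I_{N'-n}$ satisfy the hypotheses of Lemma \ref{smith}. Hence
\[
\Phi_0=U\big((I-tA)\oplus I_{N'-n}\big)V,
\]
where $U$ and $V$ are products of elementary matrices over $\mathcal A$.

Truncate each elementary factor at degree $m$. This gives $I-tA\sim\Phi_0+E$, where $E=\sum_{j>m}E_jt^j$ is a matrix over $R[t]$ that tends to $0$ uniformly on $D$ as $m\to\infty$. So the entries of $E_j$ have modulus at most $\epsilon_m\varrho^{-j}$, where $\epsilon_m\to0$. With $\Pi$ the $N'\times N$ matrix $(I\ \ 0)$, taking the Schur complement again shows that
\[
I-tA\sim\Phi:=I-tX+\Pi^{\top}E\,\Pi .
\]

\medskip\noindent\emph{Step 3. Absorbing the error.} Since $X_1=X_1\Pi^\top\Pi$, we have $\Phi=(I-tX_0)(I-H\Pi)$, where $H=\sum_{k\ge1}H_kt^k$ and
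\[
H_k=X_0^{k-1}X_1\Pi^\top-\sum_{m<j\le k}X_0^{k-j}\Pi^\top E_j .
\]
The matrices $\rho_0^{-k}X_0^k$ converge to a positive matrix, and $X_1\Pi^\top$ has no zero column. So there are $\gamma>0$ and $k_0$, independent of $m$, such that all entries of the first term are at least $\gamma\rho_0^k$ for $k\ge k_0$.

The second term vanishes for $k\le m$. As $\varrho\rho_0>1$, its entries are $O(\epsilon_m\rho_0^k)$, uniformly in $k$ and $m$. Fix $m\ge k_0$ large. Then $H_k$ is nonnegative for every $k$, and positive for $k\ge k_0$.

Take $T\ge\max(k_0,\deg\Phi)$, and put $H'=\sum_{k\le T}H_kt^k$. Comparing terms of degree at most $T+1$ gives
\[
\Phi=(I-tX_0)(I-H'\Pi)-t^{T+1}H_{T+1}\Pi .
\]
Therefore
\[
\Phi\sim\begin{pmatrix}I-tX_0&-t^TH_{T+1}\Pi\\-tI&I-H'\Pi\end{pmatrix}.
\]
To see this, subtract $X_0$ times the second block row from the first, and take the Schur complement of the identity block that results. The last $K$ columns of the matrix on the right are columns of the identity. Deleting them, together with the last $K$ rows, gives
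\[
I-tA\sim I-Y,\qquad Y=\begin{pmatrix}tX_0&t^TH_{T+1}\\t\Pi&\Pi H'\end{pmatrix}.
\]

The entries of $Y$ have nonnegative coefficients in $R$ and no constant terms. Its graph is strongly connected, because $X_0$ is primitive and $H_{T+1}$ is positive. Replace each nonzero monomial $yt^k$ in position $(i,j)$ by a path from $i$ to $j$ through $k-1$ new vertices, with edge weights $y,1,\dots,1$. The weighted adjacency matrix $A'$ of this graph is a nonnegative irreducible matrix over $R$. It has $X_0$ as a principal submatrix, so it is primitive.

The block of $I-tA'$ on the new vertices is unitriangular, and its Schur complement is $I-Y$. Thus $I-tA\sim I-tA'$, and the theorem follows from the result of \cite{BSk} quoted above. \qed

\bigskip
The constant in Theorem \ref{upper} is effective but large, and we have not tried to optimize it. We have not determined whether the term $\Lambda^2$ in part (a) can be dropped when $J$ is much smaller than $\Lambda$, nor the exact worst-case order outside the ranges of Theorem \ref{lower}. No bound on the order of $A'$ is claimed in Theorem \ref{gsc}.

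We end with a family to which the construction of \cite{L} does not apply, and for which Theorem \ref{upper} gives the true order of $N(\sigma)$.

\begin{example}\rm
For $0<\epsilon\le1/2$, let $\sigma_\epsilon$ be the list of the twelve roots of
\[
(x^6-x-1)(x^2-1)\big(x^4+\tfrac{1-\epsilon}2\big).
\]
The first factor is the characteristic polynomial of a primitive integer matrix with cycles of lengths $5$ and $6$. The other two contribute $0$ to the odd power sums, $2\epsilon$ to $s_4$, and at least $3/2$ to every other even power sum. So (i)--(iii) hold over $\R$, the gap does not depend on $\epsilon$, and
\[
s_1=s_3=0,\qquad s_2=2,\qquad s_4=2\epsilon .
\]
For $k\ne4$, the nonzero values of $s_k/\lambda_1^k$ are bounded below independently of $\epsilon$. Hence $J=\lceil2/\epsilon\rceil$ for small $\epsilon$, and $2/\epsilon\le N(\sigma_\epsilon)\le C/\epsilon$.
\end{example}

\renewcommand{\refname}{5\quad References}
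\end{document}
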